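\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate,1]{label={(\roman*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ch}{\overline{\mathfrak a_+}}
\newcommand{\bk}{\backslash}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Joint spectrum and compact quotients]{An Elstrodt--Patterson formula in higher rank and compact quotients of homogeneous spaces}
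\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a discrete subgroup $\Gamma$ of a real semisimple Lie group $G$ we prove an exact formula for the convex hull of the real part of the joint spectrum of $\Gamma\bk G/K$. In each direction it involves only finitely many values of Quint's growth indicator function. For $G=\SL_n(\R)$, temperedness of $L^2(\Gamma\bk G)$ is thus decided on a single ray. We apply this to Kobayashi's conjecture on compact quotients of reductive homogeneous spaces $G/H$, and prove the conjecture for $G=\SL_n(\R)$ outside finitely many families. In particular, for large $n$ it holds whenever $H$ is irreducible or $L^2(G/H)$ is tempered.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected non-compact semisimple linear Lie group with maximal compact subgroup $K$. For a discrete subgroup $\Gamma<G$ and a closed connected reductive subgroup $H<G$ there are three basic questions:
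\begin{enumerate}
\item Is $L^2(\Gamma\bk G)$ tempered?
\item Is $L^2(G/H)$ tempered?
\item Can $\Gamma$ act properly and cocompactly on $G/H$?
\end{enumerate}
The first two are answered by growth conditions, due to Lutsko, Weich and Wolf \cite{LWW} and to Benoist and Kobayashi \cite{BK}. If the answer to (iii) is yes for some $\Gamma$, one says that $G/H$ has a \emph{compact quotient}. Kobayashi conjectured that this happens only if some reductive subgroup of $G$ acts properly and cocompactly on $G/H$ (see \cite{Kob,KY}). For $G=\SL_n(\R)$ and $H$ proper and non-compact, no compact quotient is expected to exist.

In this article we sharpen the answer to (i) to an exact formula for the spectrum, and we use it to bring (i) and (ii) to bear on (iii).

We need some notation. Let $\mu_+\colon G\to\ch$ be the Cartan projection, $W$ the Weyl group and $\rho$ the half sum of the positive restricted roots with multiplicities. For $v\in\fa$ let $v_+$ be the element of $Wv$ in $\ch$. Quint's growth indicator function \cite{Qui} is given by $\psi_\Gamma(0)=0$ and
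\[
\psi_\Gamma(v)=\|v\|\inf_{\mathcal C\ni v}\ \inf\Big\{s\in\R\ \Big|\ \sum_{\gamma\in\Gamma,\ \mu_+(\gamma)\in\mathcal C}e^{-s\|\mu_+(\gamma)\|}<\infty\Big\},
\]
where $\mathcal C$ runs over open cones. Finally, $\widetilde\sigma_\Gamma\subseteq\fa_\C^*$ denotes the joint spectrum of the invariant differential operators on $L^2(\Gamma\bk G/K)$.

\begin{theorem}\label{thm:formula}
For every discrete subgroup $\Gamma<G$ and every $b\in\fa$,
\[
\sup_{\lambda\in\widetilde\sigma_\Gamma}\Re\lambda(b)=\frac12\max_{w\in W}\,(\psi_\Gamma-\rho)\big((b-wb)_+\big).
\]
\end{theorem}

In rank one $W=\{\pm1\}$, and this is the theorem of Elstrodt and Patterson. In general the left hand side is the support function of $\conv(\Re\widetilde\sigma_\Gamma)$. Put
\[
\mathcal D(b)=\{(b-wb)_+\mid w\in W,\ wb\neq b\}.
\]
With $b$ the first fundamental coweight, this set is very small for the classical root systems. In type $A$ it consists of the single vector $(1,0,\dots,0,-1)$. In types $B$, $C$, $BC$ and $D$ it consists of $(2,0,\dots,0)$ and $(1,1,0,\dots,0)$.

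\begin{corollary}\label{cor:ray}
Let $G$ be simple and $b\ne0$. Then $L^2(\Gamma\bk G)$ is tempered if and only if $\psi_\Gamma\le\rho$ on the finite set $\mathcal D(b)$. In particular, a discrete subgroup $\Gamma<\SL_n(\R)$ has tempered $L^2(\Gamma\bk G)$ if and only if
\[
\psi_\Gamma(1,0,\dots,0,-1)\le n-1.
\]
\end{corollary}

A group that acts properly on $G/H$ has to stay away from the directions of $H$, so Corollary~\ref{cor:ray} tends to make it small. A group that acts cocompactly has to be large. This leads to the following obstruction.

\begin{theorem}\label{thm:obstruction}
Assume that $L^2(G/H)$ is tempered.
\begin{enumerate}
\item If $\Gamma$ acts properly and cocompactly on $G/H$, then $L^2(\Gamma\bk G)$ is not tempered.
\item If $G$ is simple and $\mu_+(H)\supseteq\mathcal D(b)$ for some $b\neq0$, then $G/H$ has no compact quotient.
\end{enumerate}
\end{theorem}

The hypothesis on $\mu_+(H)$ cannot be dropped in general (Subsection~\ref{ss:standard}). For the special linear group, a quantitative form of the argument covers almost all $H$. This is our main application.

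\begin{theorem}\label{thm:sl}
There is an absolute constant $l_0$ with the following property. Let $H<\SL_n(\R)$ be non-compact, connected and reductive. If $\SL_n(\R)/H$ has a compact quotient, then up to conjugation and compact factors
\[
H=\SL_{n-l}(\R)\times H_2\qquad\text{with } 0\le l\le l_0 \text{ and } H_2<\SL_l(\R)\text{ semisimple}.
\]
\end{theorem}

There are only finitely many pairs $(l,H_2)$ up to conjugation. Hence Kobayashi's conjecture for $\SL_n(\R)$ is reduced to finitely many families indexed by $n$. We do not settle all of these families, and we have not computed $l_0$, although the proof is effective.

\begin{corollary}\label{cor:sl}
Let $n>2l_0+1$ and let $H<\SL_n(\R)$ be proper, non-compact, connected and reductive. If $H$ acts irreducibly on $\R^n$, or if $L^2(\SL_n(\R)/H)$ is tempered, then $\SL_n(\R)/H$ has no compact quotient.
\end{corollary}

\subsection{Related results}
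The starting point is \cite{LWW}. There it is shown that $L^2(\Gamma\bk G)$ is tempered if and only if $\psi_\Gamma\le\rho$ on all of $\ch$, and that polyhedral norms of $\Re\widetilde\sigma_\Gamma$ are modified critical exponents. It is also shown that $L^2(\Gamma\bk G)$ is tempered if the limit cone avoids all walls, when the rank is at least two and the type is not $A_2$. Wolf \cite{Wol} weakened the last hypothesis: the limit cone need only avoid one cone of dimension at most two for each simple root. By Corollary~\ref{cor:ray}, one or two rays suffice for the classical groups, whatever the rank. Zariski dense non-tempered subgroups of infinite covolume do exist in higher rank, as Fr\k{a}czyk and Oh showed \cite{FO}.

Many obstructions to compact quotients are known. They come from the Cartan projection and cohomological dimension \cite{Kob,Ben}, from invariant differential forms \cite{BL,Mor,Tho}, and from the dynamics of the centralizer of $H$ \cite{Zim,LZ,Sha}. Kassel and Tholozan \cite{KT} proved that proper cocompact actions are sharp, and this is essential for us. Recently Kassel, Morita and Tholozan \cite{KMT} found a homotopy theoretic obstruction. It excludes $\SL_n(\R)/\SL_m(\R)$ for all $1<m<n$, which is the case $H_2=\{e\}$ of the families left by Theorem~\ref{thm:sl}. We do not use it.

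The closest earlier work is that of Margulis \cite{Mar}, continued by Oh \cite{Oh98}, and the idea of integrating a matrix coefficient along $H$ is his. His criterion applies when the decay guaranteed by Property~(T) is integrable over $H$. Theorem~\ref{thm:formula} lets us use the tempered rate of decay instead. For $\SL_n(\R)$ this rate is larger by a factor of order $n$.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} fixes notation and collects the results we quote. In Section~\ref{sec:formula} we prove Theorem~\ref{thm:formula}, in a version that holds for every positive definite function. We expand $|\sum_w e^{t\lambda(wb)}|^2$, as in the Rankin--Selberg method, and show that each Weyl orbit in the expansion only sees the growth in its own direction. Section~\ref{sec:compact} contains the proof of Theorem~\ref{thm:obstruction}, and Section~\ref{sec:sl} that of Theorem~\ref{thm:sl}. Section~\ref{sec:examples} gives examples.

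\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We fix a Cartan decomposition $G=K\exp(\ch)K$ and the $W$-invariant norm on $\fa$ given by the Killing form. In these coordinates the Haar measure has density $O(e^{2\rho(a)})$, and
\begin{equation}\label{eq:lip}
\|\mu_+(xgy)-\mu_+(g)\|\le\|\mu_+(x)\|+\|\mu_+(y)\|\qquad(x,g,y\in G).
\end{equation}
If $u,v\in\ch$ and $u\in\conv(Wv)$, then $v-u$ is a non-negative combination of simple coroots. Hence $\rho(v-u)>0$ unless $u=v$. The letter $C$ denotes constants that may change from line to line.

\subsection{Spherical functions}
Our references are \cite[Ch.~IV]{Hel} and \cite{GV}. The elementary spherical functions satisfy
\begin{equation}\label{eq:phi}
|\phi_\lambda(e^a)|\le e^{\max_w\Re\lambda(wa)}\phi_0(e^a),\qquad
\phi_0(e^a)\le C(1+\|a\|)^De^{-\rho(a)}
\end{equation}
for $a\in\ch$ and some $D\geq 0$, as well as $\int_K\phi_\lambda(xky)\,dk=\phi_\lambda(x)\phi_\lambda(y)$.

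For $h\in C_c^\infty(K\bk G/K)$ put $\widehat h(\lambda)=\int_Gh\phi_\lambda\,dg$. Then $\widehat h(\lambda)=\int_\fa\mathcal Ah(a)e^{\lambda(a)}da$, where the Abel transform $\mathcal A$ is a bijection onto $C_c^\infty(\fa)^W$. If $\mathcal Ah$ is supported in a compact convex $W$-invariant set $\Omega$, then $h$ is supported in $K\exp(\Omega)K$. This is the Paley--Wiener theorem for convex sets, see \cite{Ank}. The inversion formula reads
\begin{equation}\label{eq:inversion}
h(g)=\int_{i\fa^*}\widehat h(\lambda)\phi_{-\lambda}(g)\,p(\lambda)\,d\lambda,\qquad p(\lambda)=\frac{\mathrm{const}}{\mathbf c(\lambda)\mathbf c(-\lambda)}.
\end{equation}
The function $p$ is $W$-invariant. By the Gindikin--Karpelevich formula there is $\delta>0$ such that $p$ is holomorphic and of polynomial growth on the tube $\|\Re\lambda\|<2\delta\|\rho\|$. We fix such a $\delta$.

\subsection{Positive definite functions and the joint spectrum}
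Let $F\neq0$ be a continuous, bi-$K$-invariant, positive definite function on $G$. Then $F=\int\phi_\lambda\,dm_F(\lambda)$ for a finite positive $W$-invariant measure $m_F$ on the set of $\lambda$ for which $\phi_\lambda$ is positive definite. These $\lambda$ have bounded real part and are \emph{Hermitian}, that is, $-\overline\lambda\in W\lambda$. Define
\[
s_F(b)=\sup_{\lambda\in\supp m_F}\Re\lambda(b),\qquad
\tau_F(v)=\rho(v)+\limsup_{t\to\infty,\ u\to v}\frac1t\log|F(e^{tu})|
\]
for $b\in\fa$ and $u,v\in\ch$. The function $s_F$ is non-negative, sublinear, even and $W$-invariant. The function $\tau_F$ is upper semicontinuous and $\tau_F(0)=0$. By \eqref{eq:phi},
\begin{equation}\label{eq:tau}
\tau_F\le s_F\quad\text{on }\ch.
\end{equation}

Let $s_\Gamma(b)$ be the left hand side in Theorem~\ref{thm:formula}. It is the supremum of $s_F(b)$ over the matrix coefficients $F(g)=\langle R(g)f,f\rangle$ of the non-zero $f\in C_c(\Gamma\bk G)^K$, because these $f$ are dense in $L^2(\Gamma\bk G)^K$. Here $R$ is the right regular representation. We use the following results.

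\begin{proposition}[{\cite[Sections 3 and 4]{LWW}}]\label{prop:lww}
For every such $F$ we have $\tau_F\le\psi_\Gamma-\rho\le s_\Gamma$ on $\ch$. Moreover, $L^2(\Gamma\bk G)$ is tempered if and only if $s_\Gamma=0$.
\end{proposition}

\subsection{Homogeneous spaces}
Reductive subgroups are always closed, connected and, after conjugation, stable under the Cartan involution. We arrange that $K_H=K\cap H$ is maximal compact in $H$ and that $\fa_H=\fa\cap\fh$ is maximal split in $\fh$. Then $\mu_+(H)=\ch\cap W\fa_H$.

For a finite-dimensional representation $U$ of $\fh$ and $v\in\fa_H$, let $\rho_U(v)$ be half the sum of the absolute values of the eigenvalues of $v$ on $U$. This is a seminorm on $\fa_H$, invariant under the Weyl group of $H$. The function $\rho_\fg$ is defined on all of $\fa$, and $\rho_\fg(v)=2\rho(v_+)$. The Haar measure of $H$ has density $O(e^{\rho_\fh(v)})$ in Cartan coordinates.

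\begin{theorem}[\cite{BK}]\label{thm:bk}
$L^2(G/H)$ is tempered if and only if $\rho_\fh\le\frac12\rho_\fg$ on $\fa_H$.
\end{theorem}

\begin{theorem}[\cite{KT}]\label{thm:kt}
If $\Gamma$ acts properly and cocompactly on $G/H$, then there is $C>0$ such that
$\|\mu_+(\gamma)\|\le C\big(1+d(\mu_+(\gamma),\mu_+(H))\big)$ for all $\gamma\in\Gamma$.
\end{theorem}

\section{The joint spectrum and the growth indicator function}\label{sec:formula}

Theorem~\ref{thm:formula} is a special case of a statement about positive definite functions. We shall need it in this generality.

\begin{theorem}\label{thm:pd}
Let $F\neq 0$ be continuous, bi-$K$-invariant and positive definite. Then for every $b\in\fa$,
\[
2s_F(b)=\max_{w\in W}\tau_F\big((b-wb)_+\big).
\]
In particular, if $G$ is simple, $b\neq0$ and $\tau_F\le0$ on $\mathcal D(b)$, then $s_F=0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:formula} and Corollary~\ref{cor:ray} from Theorem~\ref{thm:pd}]
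Let $F$ be the matrix coefficient of a non-zero $f\in C_c(\Gamma\bk G)^K$. By Proposition~\ref{prop:lww},
\[
2s_F(b)\le\max_w(\psi_\Gamma-\rho)\big((b-wb)_+\big)\le\max_ws_\Gamma(b-wb)\le2s_\Gamma(b).
\]
Taking the supremum over $f$ proves the theorem. If $G$ is simple and $\psi_\Gamma\le\rho$ on $\mathcal D(b)$, then every $s_F$ vanishes, so $L^2(\Gamma\bk G)$ is tempered. The converse is part of Proposition~\ref{prop:lww}.
\end{proof}

The test functions for Theorem~\ref{thm:pd} are multipliers in the sense of Arthur \cite{Art}. Let $\beta\in C_c^\infty(\fa)$ be real, radial and supported in the ball of radius $1/2$, and put $\widehat\beta(\lambda)=\int_\fa\beta(a)e^{\lambda(a)}da$. If $\lambda$ is Hermitian, then $\widehat\beta(\lambda)$ is real. For $v\in\ch$ define $h_v\in C_c^\infty(K\bk G/K)$ by
\[
\widehat h_v(\lambda)=\widehat\beta(\lambda)^2\sum_{w\in W}e^{\lambda(wv)}.
\]
The next lemma is a weak Huygens principle: relative to $\phi_0$, the function $h_v$ is concentrated near the vertex $v$ of its support.

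\begin{lemma}\label{lem:huygens}
For $a,v\in\ch$ we have $h_v(e^a)=0$ unless $d(a,\conv(Wv))\le1$, and
\[
|h_v(e^a)|\le C_\beta\,e^{-\delta\rho(v-a)}\phi_0(e^a).
\]
\end{lemma}

\begin{proof}
The Abel transform of $h_v$ is $\sum_w(\beta*\beta)(\cdot-wv)$. This gives the statement on the support. All factors in \eqref{eq:inversion} other than the exponentials are $W$-invariant, so
\[
h_v(e^a)=|W|\int_{i\fa^*}\widehat\beta(\lambda)^2e^{\lambda(v)}\phi_{-\lambda}(e^a)\,p(\lambda)\,d\lambda.
\]
Since $\widehat\beta$ decays rapidly in tubes, we may shift the contour to $\Re\lambda=-\delta\rho$. There $|e^{\lambda(v)}|=e^{-\delta\rho(v)}$, and $|\phi_{-\lambda}(e^a)|\le e^{\delta\rho(a)}\phi_0(e^a)$ by \eqref{eq:phi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pd}]
Write $v_w=(b-wb)_+$ and
\[
M=\max_{w\in W}\ \max_{u\in\ch\cap\conv(Wv_w)}\big(\tau_F(u)-\delta\rho(v_w-u)\big).
\]
The maximum exists by upper semicontinuity. We first show that $2s_F(b)\le M$.

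For Hermitian $\lambda$, the complex conjugate of $\sum_we^{t\lambda(wb)}$ is $\sum_we^{-t\lambda(wb)}$. Therefore
\[
\Big|\sum_{w}e^{t\lambda(wb)}\Big|^2=\sum_{w}\sum_{w'}e^{t\lambda(w'v_w)}\qquad(t\ge0).
\]
Multiplying by $\widehat\beta(\lambda)^2\ge0$ and integrating, we obtain
\[
I(t):=\int\widehat\beta(\lambda)^2\Big|\sum_we^{t\lambda(wb)}\Big|^2dm_F(\lambda)=\sum_w\int_Gh_{tv_w}(g)F(g)\,dg.
\]
By Lemma~\ref{lem:huygens} and \eqref{eq:phi}, the term with index $w$ is bounded by a polynomial in $t$ times
\[
\sup\big\{e^{-\delta\rho(tv_w-a)}e^{\rho(a)}|F(e^a)|\ \big|\ a\in\ch,\ d(a,t\conv(Wv_w))\le1\big\}.
\]
Every limit point of $a/t$ lies in $\ch\cap\conv(Wv_w)$. Hence $\limsup_{t\to\infty}\frac1t\log I(t)\le M$.

Let $\lambda_0\in\supp m_F$ and choose $\beta$ with $\widehat\beta(\lambda_0)\ne0$. If $2s>M$, then $\int_0^\infty e^{-2st}I(t)\,dt<\infty$. By Fubini's theorem, for $m_F$-almost every $\lambda$ near $\lambda_0$ the function
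\[
t\mapsto\sum_we^{t(\lambda(wb)-s)}
\]
lies in $L^2(\R_{>0})$. Its Laplace transform $\sum_w(z-\lambda(wb)+s)^{-1}$ is then holomorphic for $\Re z>0$. The residues are positive, so no pole cancels, and $\Re\lambda(b)\le s$. It follows that $\Re\lambda_0(b)\le s$. This proves $2s_F(b)\le M$.

Now let $(w,u)$ realize $M$. By \eqref{eq:tau} and the properties of $s_F$,
\[
\tau_F(u)\le s_F(u)\le s_F(v_w)\le s_F(b)+s_F(-wb)=2s_F(b).
\]
Thus $2s_F(b)\le M\le2s_F(b)-\delta\rho(v_w-u)$. This forces $u=v_w$ and $\tau_F(v_w)=2s_F(b)$. The same chain of inequalities gives $\tau_F(v_{w'})\le2s_F(b)$ for all $w'$, and the formula follows.

Under the last hypothesis of the theorem we get $s_F(b)=0$. As $G$ is simple, $\conv(Wb)$ is a neighborhood of $0$, so $s_F=0$.
\end{proof}

\section{Compact quotients and temperedness}\label{sec:compact}

All that we use about a compact quotient is contained in one matrix coefficient.

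\begin{definition}
A \emph{covering function} for $(G,H)$ is a continuous, non-negative, bi-$K$-invariant, positive definite function $F$ on $G$ such that
\begin{align}
&\int_HF(gh)\,dh\ge1&&\text{for all } g\in G,\label{eq:C1}\\
&\|\mu_+(g)\|\le C\big(1+d(\mu_+(g),\mu_+(H))\big)&&\text{whenever }F(g)\ne0.\label{eq:C2}
\end{align}
\end{definition}

The following lemma also applies to a single factor of the isotropy group.

\begin{lemma}\label{lem:cover}
Let $\widetilde G\supseteq G$ be a connected semisimple linear Lie group. Let $H'<\widetilde G$ be a reductive subgroup that commutes with $G$ and has finite intersection with it. If $\Gamma<\widetilde G$ acts properly and cocompactly on $\widetilde G/HH'$, then $(G,H)$ has a covering function. It is a matrix coefficient of $L^2(\Gamma\bk\widetilde G/H')$.
\end{lemma}

\begin{proof}
The group $\Gamma\times H'$ is unimodular and acts properly on $\widetilde G$. So $X=\Gamma\bk\widetilde G/H'$ is locally compact and carries a Radon measure of full support that is invariant under the right action of $G$. Since $X/H$ is compact, there is a non-negative $K$-invariant $f\in C_c(X)$ with $\int_Xf\ge1$ and $\int_Hf(xh)\,dh\ge1$ for all $x\in X$. Put $F(g)=\int_Xf(xg)f(x)\,dx$. Then \eqref{eq:C1} holds by Fubini's theorem.

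Suppose that $F(g)\ne0$. Then $\gamma\in\Omega\,gh'\,\Omega^{-1}$ for some $\gamma\in\Gamma$ and $h'\in H'$, where $\Omega\subseteq\widetilde G$ is a fixed compact set. Let $r=d(\mu_+(g),\mu_+(H))$. We can write $g=g_1hk$ with $h\in H$, $k\in K$ and $\|\mu_+(g_1)\|\le r$. Then $gh'=g_1(hh')k$. By \eqref{eq:lip} in $\widetilde G$, the Cartan projection of $\gamma$ lies within $C(1+r)$ of that of $HH'$. By Theorem~\ref{thm:kt} it has norm at most $C(1+r)$. Hence $\|\operatorname{Ad}(gh')\|\le e^{C(1+r)}$. The restriction of $\operatorname{Ad}(gh')$ to $\fg$ is $\operatorname{Ad}(g)$, and \eqref{eq:C2} follows.
\end{proof}

\begin{proposition}\label{prop:cover}
Let $F$ be a covering function for $(G,H)$.
\begin{enumerate}
\item $\tau_F=-\infty$ on $\mu_+(H)\setminus\{0\}$.
\item If $s_F=0$ or $\rho_\fh\neq0$, then $s_F(v)+\rho_\fh(v)>\frac12\rho_\fg(v)$ for some $v\in\fa_H$.
\end{enumerate}
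\end{proposition}

\begin{proof}
(i) Let $v\in\mu_+(H)\setminus\{0\}$. Since $d(tu,\mu_+(H))\le t\|u-v\|$, condition \eqref{eq:C2} gives $F(e^{tu})=0$ for $u$ close to $v$ and $t$ large.

(ii) Suppose that $s_F+\rho_\fh\le\frac12\rho_\fg$ on $\fa_H$. In either of the two cases there is then $a\in\ch$ with $s_F(a)<\rho(a)$. Let $t\ge1$ and $k\in K$. By \eqref{eq:lip} and \eqref{eq:C2}, $F(e^{ta}kh)$ vanishes unless $h$ lies in the set $H_t=\{h\in H\mid\|\mu_+(h)\|\le Ct\}$. We average \eqref{eq:C1} over $g=e^{ta}k$ and use the product formula for spherical functions:
\[
1\le\int_{H_t}\int_KF(e^{ta}kh)\,dk\,dh=\int_{H_t}\int\phi_\lambda(e^{ta})\phi_\lambda(h)\,dm_F(\lambda)\,dh.
\]
By \eqref{eq:phi}, the right hand side is at most a polynomial in $t$ times
\[
e^{t(s_F(a)-\rho(a))}\int_{v\in\fa_H,\ \|v\|\le Ct}e^{s_F(v)-\frac12\rho_\fg(v)+\rho_\fh(v)}\,dv.
\]
The integrand is at most $1$. So the right hand side tends to $0$ as $t\to\infty$, a contradiction.
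\end{proof}

\begin{corollary}\label{cor:nocover}
Let $G$ be simple and $L^2(G/H)$ tempered. If $\mu_+(H)\supseteq\mathcal D(b)$ for some $b\ne0$, then $(G,H)$ has no covering function.
\end{corollary}

\begin{proof}
A covering function would satisfy $s_F=0$, by Proposition~\ref{prop:cover}(i) and Theorem~\ref{thm:pd}. Then Proposition~\ref{prop:cover}(ii) contradicts Theorem~\ref{thm:bk}.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:obstruction}}
Apply Lemma~\ref{lem:cover} with $\widetilde G=G$ and $H'=\{e\}$. If $L^2(\Gamma\bk G)$ were tempered, we would have $s_F=0$, and Proposition~\ref{prop:cover}(ii) would contradict Theorem~\ref{thm:bk}. This proves (i). Part (ii) follows from Corollary~\ref{cor:nocover}.\qed

\section{Homogeneous spaces of the special linear group}\label{sec:sl}

We call a classical subalgebra of $\mathfrak{sl}(V)$ a \emph{block} if it acts by its defining representation on a direct summand of $V$ and trivially on a complement. We call $v\in\fa$ \emph{symmetric} if $v$ and $-v$ have the same eigenvalues with multiplicities. The central step is the following.

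\begin{proposition}\label{prop:sl}
There is $l_0\ge4$ with the following property. Let $l\ge l_0$, and let $\fh\subseteq\mathfrak{sl}_l(\R)$ be a non-zero sum of non-compact absolutely simple ideals. If $(\SL_l(\R),H)$ has a covering function, then either $\fh$ is the full symplectic algebra of $\R^l$, or $\fh$ has an ideal which is a block $\mathfrak{sl}_a(\R)$ with $a>l/2$.
\end{proposition}

\subsection{Reduction to Proposition~\ref{prop:sl}}
We use three known obstructions for $G=\SL_n(\R)$.
\begin{enumerate}[label=(O\arabic*)]
\item If $H\ne G$ and $\mu_+(H)$ contains every symmetric element of $\ch$, then $G/H$ has no compact quotient \cite{Ben}.
\item If $2\le a\le n-3$, then $G/\SL_a(\R)$ has no compact quotient \cite{LZ}.
\item If $G/H$ has a compact quotient, then the map $H^\bullet(\fg,\fh;\R)\to H^\bullet(\fg,\mathfrak k_H;\R)$ is injective \cite{Mor}.
\end{enumerate}
The first assertion of the next lemma goes back to \cite{BL}.

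\begin{lemma}\label{lem:morita}
If $\SL_n(\R)/H$ has a compact quotient, then the center of $H$ is compact, every simple ideal of $\fh$ is absolutely simple, and at most one of them is isomorphic to some $\mathfrak{sl}_a(\R)$ with $a\ge3$.
\end{lemma}

\begin{proof}
By a theorem of Cartan \cite{GHV}, the kernel of the Chern--Weil map $S(\fh^*)^H\to H^\bullet(\fg,\fh;\R)$ is the ideal $J$ generated by the polynomials $\operatorname{tr}X^j$ with $j\ge2$. So by (O3), every invariant polynomial on $\fh$ that vanishes on $\mathfrak k_H$ lies in $J$. As $J$ contains no non-zero linear form, the center is compact.

Compact factors of $H$ do not affect the existence of compact quotients, so we may now assume that $\fh$ is semisimple. Then $J$ is spanned by $\operatorname{tr}X^2$ in degree two and by $\operatorname{tr}X^3$ in degree three. If $\fh$ had a complex simple ideal, the imaginary part of its complex Killing form would vanish on $\mathfrak k_H$. But $\operatorname{tr}X^2$ is negative definite there. Two ideals $\mathfrak{sl}_a(\R)$ and $\mathfrak{sl}_{a'}(\R)$ with $a,a'\ge3$ would give two independent cubic invariants vanishing on $\mathfrak k_H$, which is again impossible.
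\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sl} from Proposition~\ref{prop:sl}]
By Lemma~\ref{lem:morita} we may discard compact factors and assume that $\fh$ is a non-zero sum of non-compact absolutely simple ideals. If $n<l_0$, we take $l=n$. Otherwise Lemma~\ref{lem:cover} and Proposition~\ref{prop:sl} apply to $(\SL_n(\R),H)$. The symplectic case is excluded by (O1). Hence $H=\SL_a(\R)\times H_2$ with $a>n/2$, where $H_2<\SL_l(\R)$ and $l=n-a$.

Suppose that $l\ge l_0$. Then $H_2$ is non-trivial by (O2). Lemma~\ref{lem:cover} with $H'=\SL_a(\R)$ gives a covering function for $(\SL_l(\R),H_2)$, so Proposition~\ref{prop:sl} applies again. If $H_2$ is the symplectic group of $\R^l$, then $\mu_+(H)$ contains all symmetric elements of $\ch$, contrary to (O1). Otherwise $\fh_2$ has an ideal $\mathfrak{sl}_{a'}(\R)$ with $a'>l/2\ge2$, contrary to Lemma~\ref{lem:morita}. Hence $l<l_0$.
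\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sl}]
If there is a compact quotient, then $\fh$ has an ideal which is a block $\mathfrak{sl}_{n-l}(\R)$ with $1\le l\le l_0$. So $H$ is reducible. At an element $v$ of this block with eigenvalues $(1,0,\dots,0,-1)$ we have $\rho_\fh(v)=2(n-l-1)>n-1=\frac12\rho_\fg(v)$. So $L^2(G/H)$ is not tempered.
\end{proof}

\subsection{Bounds on the spectrum}
From now on $V=\R^l$ with $l\ge3$, $G=\SL(V)$, and $\fh=\bigoplus_i\fh_i$ is as in Proposition~\ref{prop:sl}. Let $\theta_i$ be the highest restricted root of $\fh_i$ and $t_i$ its coroot. Since $t_i$ belongs to an $\mathfrak{sl}_2$-triple, its eigenvalues in any representation are integers and are symmetric about $0$. We may therefore define
\[
k=\min\{\text{number of positive eigenvalues of }v\text{ on }V\mid v\in\fa_H\setminus\{0\}\text{ symmetric}\}.
\]

We recall two facts about the real part $x=(x_1\ge\dots\ge x_l)$ of a positive definite parameter $\lambda$. Being Hermitian, it satisfies $x_i=-x_{l+1-i}$. By Vogan's classification \cite{Vog}, it is a union of strings $(\frac{a-1}2+s,\frac{a-3}2+s,\dots,\frac{1-a}2+s)$ with $|s|<\frac12$. Each string has step $1$ and meets $[-\frac12,\frac12]$. Hence
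\begin{equation}\label{eq:gaps}
x_i-x_{i+1}\le1\qquad(1\le i<l).
\end{equation}
By \cite{Oh02}, unless $\lambda$ is the parameter of the trivial representation,
\begin{equation}\label{eq:T}
x(v)\le\rho(v)-\Theta(v),\qquad\Theta(v)=\frac12\sum_{i\le l/2}(v_i-v_{l+1-i})\qquad(v\in\ch).
\end{equation}

\begin{lemma}\label{lem:spec}
A covering function $F$ for $(G,H)$ satisfies
\[
\text{\rm(i)}\ \ s_F\le\tfrac12\rho_\fg-\tfrac12\rho_V,\qquad\qquad\text{\rm(ii)}\ \ s_F\le2(k-1)\rho_V.
\]
\end{lemma}

\begin{proof}
(i) By \eqref{eq:T} the trivial representation is isolated, and $F$ converges at infinity to the mass which $m_F$ gives to it. This mass is zero by Proposition~\ref{prop:cover}(i). So \eqref{eq:T} holds on $\supp m_F$. If $c$ is a median of the $v_i$, then $2\Theta(v)=\sum|v_i-c|$. As $v$ has trace zero, $l|c|\le\sum|v_i-c|$. Thus $\sum|v_i|\le4\Theta(v)$, that is, $\Theta\ge\frac12\rho_V$.

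(ii) Let $v_0=(b_1,\dots,b_k,0,\dots,0,-b_k,\dots,-b_1)\in\mu_+(H)$ with $b_1\ge\dots\ge b_k>0$. Put $b=(b_1,\dots,b_k,0,\dots,0)$, regarded as an element of $\fa$ modulo scalars. By Theorem~\ref{thm:pd} there is a permutation $w$ with $\tau_F((b-wb)_+)=2s_F(b)\ge0$. Since $\tau_F(v_0)=-\infty$, we have $(b-wb)_+\neq v_0$. Hence the supports of $b$ and $wb$ share an index $j$.

Let $\mathcal X$ be the closure of the set of real parts of $\supp m_F$. It is compact and $W$-invariant. By \eqref{eq:tau} there is $x\in\mathcal X$ with $x(b-wb)\ge2s_F(b)$, and so $x(b)=(-x)(wb)=s_F(b)$. Let $y$ be the decreasing rearrangement of $x$, which is also that of $-x$. No permutation of $x$ increases $x(b)$. So on the support of $b$ the entries of $x$ are its $k$ largest ones, and $x_j\ge y_k$. In the same way $-x_j\ge y_k$. Thus $y_k\le0$, and \eqref{eq:gaps} gives
\[
s_F(b)\le\sum_{i\le k}b_iy_i\le\sum_{i\le k}b_i(k-i).
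\]
If $z\in\mathcal X$ is any decreasing element, then $z_i\ge z_1-(i-1)$ by \eqref{eq:gaps}. Hence $\sum_{i\le k}b_i(z_1-i+1)\le s_F(b)$, and comparison yields $z_1\le k-1$. By symmetry $|z_i|\le k-1$ for all $i$, which proves (ii).
\end{proof}

\subsection{Bounds on $\rho_\fh$}
If $v$ has eigenvalues $u_1,\dots,u_d$ on a real or complex representation $U$, then $\rho_{\End U}(v)=\sum_{i<j}|u_i-u_j|$. In particular $\rho_\fg=\rho_{\End V}$. As $\fh$ is semisimple, the $u_i$ sum to zero, so $\sum_j|u_i-u_j|\ge d|u_i|$ for each $i$. Therefore
\begin{equation}\label{eq:end}
\rho_{\End U}\ge\dim U\cdot\rho_U.
\end{equation}

\begin{lemma}\label{lem:ineq}
\begin{enumerate}
\item If each $t_i$ has at least $\kappa\geq1$ positive eigenvalues on $U$, then $\rho_\fh\le\kappa^{-1}\dim\fh\cdot\rho_U$.
\item If $V\otimes\C=\bigoplus_jU_j$ as a representation, then $\sum_j\rho_{\End U_j}/\dim U_j\le\rho_\fg/l$.
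\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that $v\in\fa_H$ is dominant for $\fh$. Choose $i$ for which $\theta_i(v)$ is largest. Then $\rho_\fh(v)\le\frac12\dim\fh\cdot\theta_i(v)$. If $v'$ is the reflection of $v$ in $\theta_i$, then
\[
2\rho_U(v)\ge\rho_U(v-v')=\theta_i(v)\rho_U(t_i)\ge\kappa\,\theta_i(v).
\]

(ii) Let $q_j(r)$ be the proportion of the eigenvalues of $v$ on $U_j$ that exceed $r$. Then
\[
\frac{\rho_{\End U_j}(v)}{\dim U_j}=\dim U_j\int_\R q_j(r)(1-q_j(r))\,dr,
\]
and similarly for $V$. The claim follows from the concavity of $q\mapsto q(1-q)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sl}]
Let $F$ be a covering function. By Proposition~\ref{prop:cover}(ii),
\begin{equation}\label{eq:fail}
s_F(v)+\rho_\fh(v)>\tfrac12\rho_\fg(v)\qquad\text{for some }v\in\fa_H.
\end{equation}
Throughout, $l$ is larger than a suitable absolute constant.

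\emph{Step 1: we have $k\le l/100$.} Suppose not. Choose a Cartan subalgebra of $\fh$ containing $\fa_H$, and let $r$ be its dimension. Each $t_i$ lies in the span of the coroots of two conjugate roots of $\fh_i\otimes\C$. In an irreducible root system, every coroot lies in the span of two coroots from any prescribed Weyl orbit. So for any root $\alpha$ of $\fh_i\otimes\C$, the element $t_i$ lies in the span of four Weyl conjugates of $\alpha^\vee$. Since $t_i$ has at least $2k$ non-zero eigenvalues on $V$, the coroot $\alpha^\vee$ has at least $k/2\geq l/200$.

The Dynkin diagram contains at least $r/2$ pairwise orthogonal simple roots. By averaging, some weight of $V\otimes\C$ is non-zero on the coroots of at least $r/400$ of them. The corresponding reflections produce at least $2^{r/400}$ distinct weights. Hence $r\le400\log_2l$, and $\dim\fh\le4r^2\le k/2$. By Lemma~\ref{lem:ineq}(i), $\rho_\fh\le\frac12\rho_V$. Together with Lemma~\ref{lem:spec}(i) this contradicts \eqref{eq:fail}.

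\emph{Step 2: there is a large constituent.} Decompose $V\otimes\C=\bigoplus_jU_j$ into irreducible representations, and let $d_j=\dim U_j$. Write $U_j=\bigotimes_{i\in I_j}U_{ij}$, where $I_j$ indexes the ideals that act non-trivially on $U_j$, and let $d_{ij}=\dim U_{ij}\ge2$. Let $e_i\ge1$ be the number of $j$ with $i\in I_j$. Let $\vartheta_{ij}\le1$ be the least constant with $\rho_{\fh_i}\le\vartheta_{ij}\rho_{\End U_{ij}}$. Put
\[
S_j=\sum_{i\in I_j}\frac{\vartheta_{ij}\,d_{ij}^2}{e_i\,d_j}.
\]
The component $v^i\in\fh_i$ of $v\in\fa_H$ is the average of $v$ over the Weyl groups of the other ideals. So for $i\in I_j$,
\[
\rho_{\fh_i}(v^i)\le\vartheta_{ij}\frac{d_{ij}^2}{d_j^2}\,\rho_{\End U_j}(v^i)\le\vartheta_{ij}\frac{d_{ij}^2}{d_j^2}\,\rho_{\End U_j}(v).
\]
We sum these inequalities with weights $1/e_i$ and apply Lemma~\ref{lem:ineq}(ii). This gives $\rho_\fh\le(\max_jS_j)\,\rho_\fg/l$. By Lemma~\ref{lem:spec}(ii) and \eqref{eq:end}, $s_F\le2(k-1)\rho_\fg/l$. In view of \eqref{eq:fail} and Step~1, there is $j$ with
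\begin{equation}\label{eq:large}
S_j>\frac l2-2(k-1)>0.48\,l.
\end{equation}

\emph{Step 3: this constituent is a block.} For $x,y\ge2$ we have $x^2+y^2\le\frac14x^2y^2+4\leq x^2y^2$. So $|I_j|\ge2$ would imply $S_j\le d_j/4+1$, contrary to \eqref{eq:large}. Thus $I_j=\{i\}$ and $S_j=\vartheta d_j/e_i$, where $\vartheta=\vartheta_{ij}$. In particular $\vartheta>0.48$ and $d_j>0.48\,l$.

Let $\kappa$ be the number of positive eigenvalues of $t_i$ on $U_j$. By Lemma~\ref{lem:ineq}(i) for $\fh_i$ and \eqref{eq:end}, $\vartheta\le\dim\fh_i/(\kappa d_j)$. Hence
\begin{equation}\label{eq:small}
\kappa\,d_j<3\dim\fh_i.
\end{equation}
So $\fh_i\otimes\C$ is classical of large rank. Let $E$ be its defining representation and $N=\dim E$. For large $N$, a non-trivial irreducible representation of dimension less than $3N^2$ is, up to duality, either $E$ or a constituent of $E\otimes E$ or $E\otimes E^*$. This is a classical consequence of Weyl's dimension formula; see also \cite[Theorem~5.1]{Lub}. A non-trivial constituent of the two tensor products has dimension at least $N(N-1)/2-1$. On it $t_i$ has at least $N/2-1$ positive eigenvalues, as one sees by pairing the largest eigenvalue on $E$ with the others. This violates \eqref{eq:small}. Hence $U_j$ is $E$ or its dual.

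Every non-trivial representation of $\fh_i\otimes\C$ has dimension at least $N=d_j$. If $e_i\ge2$, then $d_j\le l/2$ and $S_j\le l/4$, contrary to \eqref{eq:large}. So $e_i=1$, and $U_j=\fh_i(V\otimes\C)$ is defined over $\R$. It follows that $\fh_i$ is a block $\mathfrak{sl}_N(\R)$, $\mathfrak{sp}_N(\R)$ or $\mathfrak{so}(p,q)$ with $p+q=N$ and $p,q\ge1$. Each of these contains an element with eigenvalues $(1,0,\dots,0,-1)$. Therefore $k=1$, and \eqref{eq:large} becomes $\vartheta N>l/2$.

\emph{Step 4: conclusion.} If $\fh_i=\mathfrak{sl}_N(\R)$, then $N>l/2$ and we are done. In the other two cases $E$ is self-dual, so
\begin{equation}\label{eq:sym}
\rho_{\Lambda^2E}=\tfrac12\rho_{\End E}-\rho_E,\qquad\rho_{S^2E}=\tfrac12\rho_{\End E}+\rho_E.
\end{equation}
For $\mathfrak{so}(p,q)\otimes\C=\Lambda^2E$ this gives $\vartheta\le\frac12$, which is impossible. For $\mathfrak{sp}_N(\R)\otimes\C=S^2E$ it gives $\vartheta\le\frac12+\frac1N$, by \eqref{eq:end}. So $N\ge l-1$ and $\fh=\fh_i$. If $N=l-1$, then $\rho_\fg=\rho_{\End E}+2\rho_E=2\rho_\fh$. In this case $L^2(G/H)$ is tempered, and Corollary~\ref{cor:nocover} gives a contradiction. Hence $N=l$.
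\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Both rays are needed}
Let $G=\SO_0(2m,2)$ with $m\ge2$. Then $\rho(v)=mv_1+(m-1)v_2$, and $\mathcal D(b)=\{(2,0),(1,1)\}$ for $b=(1,0)$. A lattice in $\SO_0(2m,1)$ has $\psi_\Gamma(2,0)=4m-2$ and $\psi_\Gamma(1,1)=-\infty$. Theorem~\ref{thm:formula} gives $s_\Gamma(b)=m-1$, in agreement with \cite[Section~6.3]{LWW}. A lattice in $\mathrm{SU}(m,1)$ has $\psi_\Gamma(2,0)=-\infty$ and $\psi_\Gamma(1,1)=2m$, so $s_\Gamma(b)=\frac12$. Neither ray can be omitted from Corollary~\ref{cor:ray}.

\subsection{Spaces without compact quotients in every dimension}
Theorem~\ref{thm:obstruction} has no restriction on the size of $G$. It shows that none of the symmetric spaces
\begin{gather*}
\SL_{p+q}(\R)/\SO_0(p,q),\qquad\SL_{p+q}(\C)/\mathrm{SU}(p,q)\qquad(p,q\ge1),\\
\SL_n(\C)/\SO_n(\C),\qquad\SL_n(\mathbb H)/\SO^*(2n)\qquad(n\ge2),\\
\SO_{p+q}(\C)/\SO_0(p,q)\qquad(p,q\ge2,\ p+q\ge5)
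\end{gather*}
has a compact quotient. Indeed, temperedness follows from \eqref{eq:sym} or from $\fg/\fh\cong\fh$, and $\mu_+(H)$ contains $\mathcal D(b)$ for the first fundamental coweight $b$. Many of these cases were known by the methods listed in the introduction.

Lemma~\ref{lem:cover} and Corollary~\ref{cor:nocover} also reach non-tempered spaces. For $p,q\ge1$ and any reductive $H'<\SL_{n-p-q}(\R)$, they show that
\[
\SL_n(\R)/\big(\SO_0(p,q)\times H'\big)
\]
has no compact quotient.

\subsection{A tempered space with compact quotients}\label{ss:standard}
Let $G=\SO_0(4n,4)$ and $H=\Sp(n,1)$. Then $\fa_H$ is spanned by $v=(1,1,1,1)$, and $\rho_\fh(v)=4n+2\le8n-2=\rho(v)$. So $L^2(G/H)$ is tempered. A cocompact lattice $\Gamma<\SO_0(4n,3)$ acts properly and cocompactly on $G/H$ (see \cite{KY}). As Theorem~\ref{thm:obstruction}(i) requires, $L^2(\Gamma\bk G)$ is not tempered. Indeed $\psi_\Gamma(1,0,0,0)=4n+1$, whereas $\rho(1,0,0,0)=2n+1$.

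\end{document}
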